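\documentclass[11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{problem}[equation]{Problem}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}\newcommand{\CC}{\mathbb C}\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}\newcommand{\II}{\mathbb I}\newcommand{\JJ}{\mathbb J}
\newcommand{\ex}{\mathbf e}\newcommand{\ind}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}\newcommand{\cC}{\mathcal C}\newcommand{\ft}{\mathfrak t}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf Step #1.}}

\begin{document}
\title[Multi-parameter averages along generalized polynomials]{On multi-parameter variants of the Bergelson--Leibman ergodic theorem and Bourgain's logarithmic lemma}
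\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study ergodic averages of commuting transformations along integer-valued generalized polynomials, taken over rectangles whose sides grow independently. We show that they converge almost everywhere and satisfy a maximal inequality on $L^p$ for $1<p<\infty$. The proof carries the multi-parameter circle method of Bourgain, Mirek, Stein and Wright over to nilpotent groups. Since the major arcs have irrational centers, it also needs a multi-parameter form of Bourgain's logarithmic lemma. This was known for rational frequencies. We obtain it for arbitrary separated frequencies from the noncommutative maximal ergodic theorem.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{A brief history}
A \emph{generalized polynomial} on $\ZZ^k$ is a function built from real polynomials by finitely many additions, multiplications and integer parts. Examples are $\lfloor\sqrt2\,n_1^2n_2^3\rfloor$ and $n_1\lfloor\alpha n_2\lfloor\beta n_1n_2\rfloor\rfloor$. In 2007 Bergelson and Leibman \cite{BL} related these functions to flows on nilmanifolds and deduced a mean ergodic theorem. If $u_1,\dots,u_d$ are integer-valued generalized polynomials and $T_1,\dots,T_d$ are commuting invertible measure-preserving maps, then the averages of $f(T_1^{u_1(n)}\cdots T_d^{u_d(n)}x)$ along any F{\o}lner sequence converge in $L^2$.

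Pointwise convergence along all F{\o}lner sequences fails already for $u(n)=n$, see \cite{AJ}. The classical setting for a pointwise theorem in several variables is that of Dunford \cite{Dun} and Zygmund \cite{Zyg}. One averages over the rectangles $Q_N:=[N_1]\times\dots\times[N_k]$, where $[N_i]:=(0,N_i]\cap\ZZ$, with no relation between the sides. Writing $\EE$ for a normalized sum, we put
\begin{equation}\label{eq:A}
A_Nf(x):=\EE_{n\in Q_N}f(T_1^{u_1(n)}\cdots T_d^{u_d(n)}x).
\end{equation}

For ordinary polynomials, the pointwise convergence of \eqref{eq:A} is the Bellow--Furstenberg problem. Its one-parameter case goes back to Bourgain \cite{B}. Bourgain, Mirek, Stein and Wright \cite{BMSW} developed a multi-parameter circle method to treat $k\ge2$ and $d=1$. In 2026 Hejna-{\L}y\.zwa, Kim, Langowski, Mirek, Song and Wright \cite{HKL} settled all $d$ and $k$.

The literature contains much less once integer parts are allowed. Bourgain \cite[Section 8]{B} treated $\lfloor P(n)\rfloor$ for real polynomials $P$ of one variable. Daskalakis \cite{Das} treated $n\lfloor n\sqrt r\rfloor$ for rational $r>0$, on $L^p$ with $p\ge2$, and asked about arbitrary generalized polynomials. Both results have $k=1$. Our subject is the multi-parameter question.

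\begin{problem}\label{prob}
Let $k\ge2$, and let $u_1,\dots,u_d:\ZZ^k\to\ZZ$ be generalized polynomials. For a bounded function $f$ on a probability space, do the averages \eqref{eq:A} converge almost everywhere as $\min_iN_i\to\infty$?
\end{problem}

\begin{theorem}\label{thm:0}
The answer to Problem \ref{prob} is affirmative for all $d$ and $k$.
\end{theorem}

A specific obstacle separates $k\ge2$ from $k=1$. The exponential sums attached to \eqref{eq:A} are large near irrational frequencies. With one parameter, arbitrary frequencies are handled by Bourgain's logarithmic lemma \cite[Section 4]{B}, whose proof counts jumps along a linearly ordered set of scales. Krause, Mirek and Trojan \cite{KMT} proved a two-parameter version for rational frequencies. To our knowledge the case of arbitrary frequencies has remained open. We settle it in Theorem \ref{thm:log}.

\subsection{Statement of the main results}
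Theorem \ref{thm:0} is contained in the following ergodic theorem.

\begin{theorem}\label{thm:main}
Let $T_1,\dots,T_d$ be commuting invertible measure-preserving transformations of a $\sigma$-finite measure space $X$. Let $u_1,\dots,u_d:\ZZ^k\to\ZZ$ be generalized polynomials, and let $f\in L^p(X)$.
\begin{itemize}
\item[(i)] (Mean ergodic theorem) If $1<p<\infty$, then $A_Nf$ converges in $L^p(X)$ as $\min_iN_i\to\infty$.
\item[(ii)] (Pointwise ergodic theorem) If $1<p<\infty$, then $A_Nf$ converges almost everywhere as $\min_iN_i\to\infty$.
\item[(iii)] (Maximal ergodic theorem) If $1<p\le\infty$, then
\[
\big\|\sup_{N\in\ZZ_+^k}|A_Nf|\big\|_{L^p(X)}\le C\|f\|_{L^p(X)}.
\]
The constant depends on $p$, $k$, the formulas defining the $u_j$, and the degrees of the polynomials in these formulas. It does not depend on their coefficients.
\end{itemize}
\end{theorem}

We make four comments.
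\begin{itemize}
\item[1.] No Diophantine condition is imposed. For $k\ge2$, part (ii) appears to be new even for $d=1$ and $u_1=\lfloor P\rfloor$ with a general real polynomial $P$. Part (i) is essentially in \cite{BL}.
\item[2.] Ordinary polynomials give the maximal and pointwise theorems of \cite{BMSW,HKL}, which we do not assume. Those papers also prove uniform oscillation inequalities. We prove only the weaker inequality \eqref{eq:osc}, which suffices for convergence.
\item[3.] Part (ii) is false for $p=1$, already for the squares \cite{BM}.
\item[4.] We quote three substantial results: Theorems \ref{thm:GT}, \ref{thm:JX} and \ref{thm:IW}. The last one is used only in the $\ell^p$ argument of Section \ref{sec:lp}.
\end{itemize}

Our second result is the multi-parameter logarithmic lemma.

\begin{theorem}\label{thm:log}
Let $\Lambda\subset\RR^R$ consist of $K\ge2$ points at mutual $\ell^\infty$ distance at least $1$. For $j\in\NN^R$ let $\Delta_j:=\prod_{i=1}^R(-2^{-j_i-1},2^{-j_i-1})$. Then
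\[
\Big\|\sup_{j\in\NN^R}\big|\mathcal F^{-1}(\ind_{\Lambda+\Delta_j}\mathcal Ff)\big|\Big\|_{L^2(\RR^R)}\le C_R(\log K)^R\|f\|_{L^2(\RR^R)}.
\]
\end{theorem}

\subsection{Overview of the paper}
The strategy comes from \cite{BMSW}. There the parameter space is divided according to which monomials dominate. The short variable is frozen, and the circle method is run in the long one. The supremum over the long scale is then estimated with a gain that is summable in the short scale. The gain comes from the Cauchy--Schwarz inequality and an averaged bound for partially complete exponential sums.

We use the fact that a generalized polynomial has \emph{hidden} short variables. If $\alpha$ is very close to $a/q$, then $q\lfloor\alpha n\rfloor-an$ takes only about $q$ values over a long range of $n$. It can therefore be frozen like a short side of the rectangle.

Section \ref{sec:2} collects tools, and Section \ref{sec:3} rewrites \eqref{eq:A} as a sum over lattice points in a nilpotent group. Section \ref{sec:4} divides the parameter space and freezes all short variables, visible or hidden. Section \ref{sec:5} contains a Weyl inequality. It also shows that most frozen sums change at the same scales, which replaces the bound for partially complete sums. (A rigidity property of major arcs is central in \cite{HKL} as well.) Section \ref{sec:6} proves Theorem \ref{thm:log} and related estimates. Section \ref{sec:7} completes the proof by induction.

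\section{Notation and useful tools}\label{sec:2}

\subsection{Basic notation}
Let $\NN:=\{0,1,\dots\}$ and $\ex(t):=e^{2\pi it}$. Fix $\tau\in(1,2]$ and put $\DD:=\{\tau^j:j\in\NN\}$. A \emph{scale} is an element $N\in\DD^k$. The vectors $Nt$ and $n/N$ are formed coordinatewise, and $N^\alpha:=\prod_iN_i^{\alpha_i}$. Fix a smooth function $\eta$ with $\ind_{[-1,1]}\le\eta\le\ind_{[-2,2]}$.

For a vector or a polynomial map, $|\cdot|$ is the largest modulus of a coordinate or coefficient. It has \emph{height} at most $K$ if these numbers are rational, with numerators and denominators bounded by $K$. The parameters $K,L,H,B$ are at least $10$. Constants may depend on $\tau$, on $p$, and on all dimensions and degrees, but not on coefficients.

We write $\widehat f(\xi):=\sum_xf(x)\ex(x\cdot\xi)$ for $\xi\in[0,1)^d$, and $\mathcal T[a]$ for the operator with multiplier $a$. For a family $a=(a_N)$ of multipliers, $\|a\|_*$ is the norm of $f\mapsto\sup_N|\mathcal T[a_N]f|$ on $\ell^2(\ZZ^d)$. It dominates $\|a\|_\infty:=\sup_N\|a_N\|_{L^\infty}$.

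\subsection{Coordinate groups}
A \emph{coordinate group} of dimension $m\ge0$ and height at most $K$ is $G=\RR^m$ with a group law
\[
(xy)_i=x_i+y_i+b_i(x_1,\dots,x_{i-1},y_1,\dots,y_{i-1}),
\]
where the $b_i$ are polynomials of height at most $K$. We require that $\ZZ^m$ is a subgroup, that each $t\mapsto te_i$ is a homomorphism, and that $x=(x_1e_1)\cdots(x_me_m)$. This is a nilpotent Lie group with a lattice, written in Mal'cev coordinates \cite[Appendix A]{GT}. Lebesgue measure is a Haar measure. Inversion, $\exp$ and $\log$ are polynomial maps of height $K^{O(1)}$.

By triangularity, each $x\in G$ has a unique $\langle x\rangle\in\ZZ^m$ with $x\langle x\rangle\in[0,1)^m$. For the same reason, both $\psi=\ind_{[0,1)^m}$ and $\psi(x)=\prod_i(1-|x_i|)_+$ satisfy
\begin{equation}\label{eq:psi}
\sum_{\gamma\in\ZZ^m}\psi(x\gamma)=1.
\end{equation}
A \emph{horizontal character} is a homomorphism $\chi:G\to\RR$ with $\chi(\ZZ^m)\subseteq\ZZ$. It is a linear form with integer coefficients.

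Take an integer $D\ge2$ larger than the degrees of the $b_i$, and give the $i$-th coordinate weight $D^i$. A left or right translation changes a polynomial on $G$ only by terms of lower weighted degree. We use three constructions.

\smallskip\noindent(G1) Let $V$ be the space of polynomials on $G$ up to a given weighted degree. Define a product on $G\times V$ by
\[
(x,v)(x',v'):=(xx',v(x'\,\cdot)+v').
\]
Use the basis $\prod_i\binom{x_i}{a_i}$ of $V$, in order of decreasing weighted degree. We get a coordinate group $G\ltimes V$ of height $K^{O(1)}$. Its lattice consists of the pairs with $x\in\ZZ^m$ and $v$ integer-valued on $\ZZ^m$. Its last coordinate is $v(0)$, and the constants in $V$ are central. Similar semidirect products appear in \cite{GTZ}.

\smallskip\noindent(G2) For a given $D_0$, the polynomial maps $x:\RR\to G$ with $\deg x_i\le D_0D^i$ form a group $\widetilde G$ under pointwise multiplication. The coefficients of $x_1,\dots,x_m$ in the basis $\binom aj$ make it a coordinate group of height $K^{O(1)}$. The evaluation $x\mapsto x(a)$ is a homomorphism to $G$, and it is a rational polynomial in $(a,x)$.

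\smallskip\noindent(G3) Let $g:\RR^k\to G$ be a polynomial map and $\chi\neq0$ a horizontal character, with $|g|,|\chi|\le K$. Write $\chi\circ g=\beta+p_0$, where $p_0$ has integer coefficients and $|\beta|\le1/2$. Choose $i$ with $\chi(e_i)\ne0$, and put $v(t):=te_i/\chi(e_i)$. Then $v(-\beta)\,g\,v(-p_0)$ takes values in $\ker\chi$. By \cite[Proposition A.10]{GT} there are a coordinate group $G'$ of dimension $m-1$ and an isomorphism $\iota:G'\to\ker\chi$. Here $G'$, $\iota$ and $\iota^{-1}$ are given by polynomials of height $K^{O(1)}$. Thus
\[
g(n)=v(\beta(n))\,\iota(g'(n))\,v(p_0(n)),\qquad|g'|\le K^{O(1)}.
\]

\subsection{Equidistribution}
Write $(\chi\circ g)_\alpha$ for the coefficient of $n^\alpha$ in $\chi\circ g$. We call $N\in[1,\infty)^k$ \emph{$L$-generic} for $g$ if every $N_i\ge L$ and there is no horizontal character with
\begin{equation}\label{eq:res}
0<|\chi|\le L,\qquad N^\alpha\operatorname{dist}((\chi\circ g)_\alpha,\ZZ)\le L\quad\text{for all }\alpha\ne0.
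\end{equation}

\begin{theorem}[Green--Tao]\label{thm:GT}
There is a constant $C$ with the following property. Let $G$ have height at most $K$, and let $N$ be $K^C$-generic for $g$. Let $F:G\to\CC$ be right $\ZZ^m$-invariant, bounded by $1$, and $1$-Lipschitz on $[-2,2]^m$. Then $|\EE_{n\in Q_N}F(g(n))-\int_{[0,1)^m}F|\le1/K$.
\end{theorem}

This is \cite[Theorem 8.6]{GT}, in the form given in the erratum, which allows unequal sides when none is small. To match the settings, note that the subgroups $\{x_1=\dots=x_j=0\}$ form a central series. Repeating its terms boundedly many times gives a filtration for which $g$ is a polynomial sequence \cite[Lemma 6.7]{GT}. The metrics are compared in \cite[Lemma A.4]{GT}.

If $q$ is a multiple of the denominators of the $b_i$, then $q\ZZ^m$ is a subgroup, because the $b_i$ have no constant or linear terms.

\begin{lemma}\label{lem:E}
There is a constant $C$ such that the following holds if $G$ has height at most $K$ and $N$ is $K^C$-generic for $g$.
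\begin{itemize}
\item[(a)] Let $q\le K$ be as above. Let $F(n,t,x)$, defined on $\ZZ^k\times[0,1]^k\times G$, be $q$-periodic in $n$ and right $q\ZZ^m$-invariant in $x$. Suppose it is bounded by $K$, and $K$-Lipschitz in $(t,x)$ for $|x|\le2q$. Then $\EE_{n\in Q_N}F(n,n/N,g(n))$ is within $O(1/K)$ of the mean of $F$ over $[q]^k\times[0,1]^k\times G/q\ZZ^m$.
\item[(b)] Let $\omega$ be a function on $\ZZ^{k+m}$ with period at most $K$ and mean $\overline\omega$. Let $\Phi(t,h)$ be $K$-Lipschitz on $[0,1]^k\times G$ and supported in $|h|\le K$. If $|\omega|,|\Phi|\le1$, then
\[
\EE_{n\in Q_N}\sum_{\gamma\in\ZZ^m}\omega(n,\gamma)\Phi(n/N,g(n)\gamma)=\overline\omega\int\Phi+O(1/K).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Up to a proportion $O(K^{-4})$, split $Q_N$ into sets $n_0+qQ_{N^*}$ with $N_i^*=\lfloor N_i/K^5\rfloor$. On each set we can freeze the first two arguments of $F$. Apply Theorem \ref{thm:GT} to $g(n_0+q\,\cdot)$ and the lattice $q\ZZ^m$, with parameter $K^{O(1)}$. Its hypothesis holds. Indeed, given a character violating it, substitute $(n-n_0)/q$ for $n$ and multiply by $q^{1+\deg g}$. This gives \eqref{eq:res} for $g$ and $N$ with $L=K^{O(1)}$.

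(b) Choose a sufficiently divisible $q\le K^{O(1)}$. Then $\omega(n,\cdot)$ is left $q\ZZ^m$-invariant, so (a) applies to $\sum_\gamma\omega(n,\gamma)\Phi(t,x\gamma)$ with parameter $K^{O(1)}$. The mean is computed by unfolding, since $[q]^m$ represents the cosets of $q\ZZ^m$ in $\ZZ^m$.
\end{proof}

Replacing $K$ by a power improves the error to any fixed power of $1/K$. We do this without comment.

\section{Basic reductions and ergodic theorems: Proof of Theorem \ref{thm:main}}\label{sec:3}

\subsection{Removing the integer parts}
The next lemma is a variant of the representation theorem of \cite{BL}.

\begin{lemma}\label{lem:rep}
For $u=(u_1,\dots,u_d)$ as in Theorem \ref{thm:main} one has $u(n)=\pi P(n,\langle g(n)\rangle)$. Here $g$ is a polynomial map into a coordinate group $G$ with $|g|\le1$, $P:\ZZ^{k+m}\to\ZZ^{d'}$ is a polynomial map, and $\pi:\ZZ^{d'}\to\ZZ^d$ is a homomorphism. The group $G$, the map $P$, and a bound for $\deg g$ do not depend on the coefficients occurring in $u$.
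\end{lemma}

\begin{proof}
Consider the functions $w(n,\langle g(n)\rangle)$, where $G$, $g$ and the real polynomial $w$ are arbitrary. They include the polynomials. Taking direct products shows that they are closed under sums and products. To take an integer part, put $\tilde g(n):=(g(n),w(n,\cdot))\in G\ltimes V$ and $(\gamma,v):=\langle\tilde g(n)\rangle$. Then $\gamma=\langle g(n)\rangle$, and the last coordinate of $\tilde g(n)(\gamma,v)$ is $w(n,\gamma)+v(0)\in[0,1)$. So $\lfloor w(n,\gamma)\rfloor=-v(0)$, which is minus a coordinate of $\langle\tilde g(n)\rangle$.

Since $u_j=\lfloor u_j\rfloor$, we get $u(n)=P_0(\langle g(n)\rangle)$ with an integer linear map $P_0$. Choose, one coordinate at a time, a polynomial map $\rho$ with integer coefficients such that $|g\rho|\le1$. Then $\langle g(n)\rangle=\rho(n)\langle g(n)\rho(n)\rangle$. The polynomial map $P_0(\rho(n)\gamma)$ is integer-valued and has bounded degree. Hence it equals $\pi P(n,\gamma)$, where $P$ lists all products of binomial coefficients in $(n,\gamma)$ up to that degree.
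\end{proof}

Replacing the transformations by suitable products of their powers, we may assume that $\pi$ is the identity.

\subsection{The model operators}
A \emph{datum} $(G,g,\phi,E,P)$ of \emph{complexity} at most $K$ consists of:
\begin{itemize}
\item a coordinate group $G$ of height at most $K$, and a polynomial map $g:\RR^k\to G$ with $|g|\le K$;
\item a $K$-Lipschitz weight $\phi:[0,1]^k\times G\to[0,1]$, supported in $[0,1]^k\times[-K,K]^m$;
\item a set $E\subseteq\ZZ^{k+m}$ that is $q$-periodic for some $q\le K$;
\item a polynomial map $P:\RR^{k+m}\to\RR^d$ of height at most $K$ with $P(E)\subseteq\ZZ^d$.
\end{itemize}
Its \emph{type} is $(k,m)$, and types are ordered lexicographically. We allow $k=0$, in which case there is only one scale. The datum defines measures on $\ZZ^d$ by
\[
\mu_N:=\EE_{n\in Q_N}\sum_{\gamma\in\ZZ^m}\ind_E(n,\gamma)\,\phi(n/N,g(n)\gamma)\,\delta_{P(n,\gamma)}.
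\]
By triangularity, $\|\mu_N\|_1\le(2K+1)^m\le K^{2m}$.

We call $g$ \emph{irrational} if, for every horizontal character $\chi\ne0$, some $(\chi\circ g)_\alpha$ with $\alpha\ne0$ is not an integer. In that case, for each $L$, all scales with $\min_iN_i$ large enough are $L$-generic.

\begin{theorem}\label{thm:model}
Consider a datum of complexity at most $K$, and let $\kappa>0$.
\begin{itemize}
\item[(a)] For $1<p\le\infty$ and every finite set $\II$ of scales,
\[
\big\|\sup_{N\in\II}|\mu_N*f|\big\|_{\ell^p}\lesssim_\kappa K^\kappa\Big(\sup_{N\in\II}\|\mu_N\|_1+K^{-1}\Big)\|f\|_{\ell^p}.
\]
\item[(b)] If $g$ is irrational, there is $C_\kappa$, depending also on the datum, with the following property. For all $M_1<\dots<M_{J+1}$ in $\DD$ with $M_1\ge C_\kappa$,
\begin{equation}\label{eq:osc}
\sum_{j=1}^J\Big\|\sup_{N\in\DD^k\cap[M_j,M_{j+1}]^k}|(\mu_N-\mu_{(M_j,\dots,M_j)})*f|\Big\|_{\ell^2}^2\le(C_\kappa+\kappa J)\|f\|_{\ell^2}^2.
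\end{equation}
\end{itemize}
\end{theorem}

The proof is given in Section \ref{sec:7}. By Calder\'on's principle \cite{Cal}, both inequalities pass to measure-preserving actions of $\ZZ^d$.

\subsection{Splitting along a factorization}
Divide the variables into two possibly empty groups, $n=(a,n')$ with $n'\in\RR^{k'}$. A \emph{factorization} of $g$ is an identity
\begin{equation}\label{eq:fact}
g(n)=\eps(n)\,\iota_a(g'(n'))\,\rho(n).
\end{equation}
Here $g'$ is a polynomial map into a coordinate group $G'$ of dimension $m'$, and $\eps$ is a real polynomial map. Each $\iota_a:G'\to G$ is a homomorphism. The maps $\rho$ and $(a,x)\mapsto\iota_a(x)$ are polynomials with rational coefficients.

For $y=(a,z)\in\RR^{k-k'}\times G$ put
\[
\gamma_y(n',x):=\rho(n)^{-1}\iota_a(x)z,\qquad P_y(n',x):=P(n,\gamma_y(n',x)).
\]
Let $E_y$ be the set of $(n',x)\in\ZZ^{k'+m'}$ with $(n,\gamma_y(n',x))\in E$. Let $\psi$ satisfy \eqref{eq:psi} on $G'$. For $n\in\ZZ^k$ and any $\Phi$ of bounded support on $G$,
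\begin{multline}\label{eq:split}
\sum_\gamma\ind_E(n,\gamma)\Phi(g(n)\gamma)\delta_{P(n,\gamma)}\\
=\sum_{z}\sum_{x\in\ZZ^{m'}}\ind_{E_y}(n',x)\,\psi(g'(n')x)\,\Phi\big(\eps(n)\iota_a(g'(n')x)z\big)\,\delta_{P_y(n',x)}.
\end{multline}
To see this, insert $\sum_x\psi(g'(n')x)=1$ and substitute $z=\iota_a(x)^{-1}\rho(n)\gamma$. The variable $z$ runs over $q^{-1}\ZZ^m$, where $q$ is a common denominator of this polynomial in $(n,x,\gamma)$.

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:rep}, $A_N$ is given by the measure $\mu_N$ with $E=\ZZ^{k+m}$ and the discontinuous weight $\phi(t,h)=\ind_{[0,1)^m}(h)$. Majorize this weight by a Lipschitz one, and enlarge each rectangle to a dyadic one. Then (iii) follows from Theorem \ref{thm:model}(a).

By (iii), it suffices to prove (ii) for $0\le f\in L^1\cap L^\infty$. If $g$ is not irrational, apply (G3) with a constant $\beta$, and repeat. After at most $m$ steps we reach \eqref{eq:fact} with $n'=n$, constant $\eps$, and irrational $g'$. Use \eqref{eq:split} with $\psi=\ind_{[0,1)^{m'}}$. It writes $A_N$ as a finite sum of model operators for $g'$ whose weights are indicators of bounded semialgebraic sets.

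Such sets are Jordan measurable. So each weight lies between two Lipschitz weights $\phi^-\le\phi^+$ with $\int(\phi^+-\phi^-)$ as small as we wish. The averages with weights $\phi^\pm$ converge almost everywhere along $\DD^k$. Otherwise there would be $c>0$ and sequences $(M_j)$, starting arbitrarily late, for which every term in the transferred inequality \eqref{eq:osc} exceeds $c$. This is impossible for small $\kappa$ and large $J$. By Lemma \ref{lem:E}(b), the two limits differ by at most $\|f\|_\infty\int(\phi^+-\phi^-)$. Hence $A_Nf$ converges almost everywhere along $\DD^k$.

Take $\tau=2^{1/j}$ with $j\in\ZZ_+$. The limit $f^*$ does not depend on $j$, since $\DD$ contains the powers of $2$. By positivity, the lower and upper limits of $A_Nf$ over $\ZZ_+^k$ lie between $\tau^{-k}f^*$ and $\tau^kf^*$. Letting $j\to\infty$ gives (ii). Dominated convergence gives (i).\qed

\section{Decomposition of the parameter space}\label{sec:4}

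In \cite{BMSW} the scales are sorted by the sizes of the monomials $N^\alpha$, through the backwards Newton diagram. Here each monomial carries a real coefficient, which may depend on the frequency. We sort the scales by the sizes of these products.

\subsection{Charts}
For $x,x'\ge0$, write $x\approx_Bx'$ if $x=x'$, or both are less than $1/B$, or both exceed $B$. This is an equivalence relation. If $X$ is within a factor $B'$ of $\delta$, then
\begin{equation}\label{eq:approx}
U\delta\approx_{BB'}U'\delta\quad\Longrightarrow\quad UX\approx_BU'X\qquad(U,U'>0).
\end{equation}

A \emph{gauge} of level $B$ is a function $\delta(\xi)=|\ell(\xi)-b(\xi)|$, where $\ell$ is a real linear form and $b$ is measurable with at most $B$ values. Nonnegative constants are gauges. A \emph{chart} of level $B$ is a list of $O(1)$ pairs $(\alpha_i,\delta_i)$, where $\alpha_i\in\NN^k$ and $\delta_i$ is such a gauge. For each $\xi$ it defines an equivalence relation on scales:
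\[
N\sim_\xi M\quad\text{if}\quad N^{\alpha_i}\delta_i(\xi)\approx_BM^{\alpha_i}\delta_i(\xi)\text{ for all }i.
\]
There are $O((\log B)^{O(1)})$ classes.

A family of multipliers $\ft=(\ft_N)$ is \emph{tame} at level $B$ if, for some chart of that level, $\ft_N(\xi)=\ft_M(\xi)$ whenever $N\sim_\xi M$. A sum of two tame families is tame at the larger of their levels. Any number of families that are tame for the same chart may be added. They may also be multiplied by functions of $\xi$.

\begin{lemma}\label{lem:cluster}
Let $\cL:\RR^s\to\RR^{s'}$ and $w:\RR^d\to\RR^s$ be linear, and let $z$ range over the vectors of height at most $B$.
\begin{itemize}
\item[(a)] Every nonzero $|\cL z|$ is within a factor $B^{O(1)}$ of one of at most $s$ constants.
\item[(b)] There are $O(1)$ gauges of level $B^{O(1)}$ such that, at each $\xi$, every nonzero $|\cL(w(\xi)-z)|$ is within a factor $B^{O(1)}$ of one of them.
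\end{itemize}
\end{lemma}

\begin{proof}
(a) Choose $z_1,\dots,z_s$ successively, with $z_i$ minimizing $|\cL z|$ outside the span of its predecessors. Given $z\neq0$, let $i$ be least with $z\in\operatorname{span}(z_1,\dots,z_i)$. Minimality and Cramer's rule give $|\cL z_i|\le|\cL z|\le B^{O(1)}|\cL z_i|$.

(b) Let $z^*(\xi)$ be a measurable minimizer of $|\cL(w(\xi)-z)|$. The moduli of the coordinates of $\cL(w(\xi)-z^*(\xi))$ are gauges. Each $|\cL(w(\xi)-z)|$ is within a factor $3$ of the minimum, or within a factor $2$ of $|\cL(z-z^*(\xi))|$. Apply (a) to the latter.
\end{proof}

Together with \eqref{eq:approx}, part (a) has the following consequence. Given $O(1)$ linear maps $\cL_i$ and exponents $\alpha_i$, the scales split into $O((\log B)^{O(1)})$ cells such that, for $N,M$ in the same cell,
\begin{equation}\label{eq:cells}
N^{\alpha_i}|\cL_iz|\approx_BM^{\alpha_i}|\cL_iz|\quad\text{for all $i$ and all $z$ of height at most $B$.}
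\end{equation}

\subsection{Factorization on cells}
The following is a version of the factorization theorem of \cite{GT} that covers all scales at once, including those with short sides.

\begin{proposition}\label{prop:fact}
Let $G$ have height at most $L$, let $|g|\le L$, and let $A\ge1$. Then $\DD^k$ splits into $O_A((\log L)^{O(1)})$ cells. For each cell $\JJ$ there are $H\in[L,L^{O_A(1)}]$ and a factorization \eqref{eq:fact} with the following properties, where $N=(N^\circ,N')$ is split like $n=(a,n')$.
\begin{itemize}
\item[(a)] $G'$, $\iota$ and $\rho$ have height at most $H$, and $|g'|\le H$. All dimensions and degrees are bounded independently of $A$.
\item[(b)] $N^\circ$ is constant on $\JJ$, with entries at most $H$. For $N\in\JJ$, the scale $N'$ is $H^A$-generic for $g'$.
\item[(c)] There is a polynomial map $\eps_\JJ$ such that $|\eps(N\,\cdot)|\le H$ and $|\eps(N\,\cdot)-\eps_\JJ|\le H^{-A}$ for $N\in\JJ$.
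\item[(d)] $(k',m')\le(k,m)$. The inequality is strict unless all scales in $\JJ$ are $L$-generic for $g$.
\end{itemize}
\end{proposition}

\begin{proof}
We first ignore the condition involving $\eps_\JJ$ and use induction on $(k,m)$. The $L^A$-generic scales form one cell, with the trivial factorization. Two kinds of scales remain.

\step1 Suppose that some $N_i<L^A$. There are $O_A(\log L)$ choices of $i$ and $N_i$, and we fix one. Regard $g$ as a polynomial map of the other $k-1$ variables, with values in the group $\widetilde G$ of (G2). Factorize it by induction and evaluate at $n_i$. This gives \eqref{eq:fact}, with $n_i$ among the variables $a$.

\step2 Suppose that \eqref{eq:res} holds with $L^A$ in place of $L$. Apply \eqref{eq:cells}, with $B=L^{O(A)}$, to the linear forms $(\chi,p_0)\mapsto(\chi\circ g-p_0)_\alpha$. On each cell, a character that satisfies \eqref{eq:res} at one scale does so at all scales. Apply (G3) to this character. Then $|\beta(N\,\cdot)|\le L^A$ throughout the cell. Factorize the resulting map $g'$ by induction and substitute.

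\step3 In both cases we call the induction hypothesis with parameters $L^{CA}$ and $CA$. If it returns $H_1$, the composed objects have size and height at most $H_1^{O(1)}$, with an exponent independent of $A$ and $C$. So $H=H_1^C$ works when $C$ is large.

Finally, for each coefficient $c$ of each monomial $n^\alpha$ in $\eps$, subdivide the cell according to the value of $\max\{N^\alpha|c|,H^{-A}\}$. This takes $O_A(\log H)$ values. Let $\eps_\JJ:=\eps(N\,\cdot)$ for any one $N$ in the new cell. This gives (c).
\end{proof}

\subsection{Freezing the short variables}\label{sec:freeze}
Consider a datum of complexity at most $L$ and a cell $\JJ$ as above. Use \eqref{eq:split} with $\Phi=\phi(n/N,\cdot)$ and the Lipschitz choice of $\psi$. Only points $y=(a,z)$ with $a\in Q_{N^\circ}$ and $z$ of height $H^{O(1)}$ contribute. Let $Y$ be the set of all such points, and define
\[
\phi_y(t',h):=\frac{\psi(h)}{\#Q_{N^\circ}}\,\phi\big(t,\eps_\JJ(t)\iota_a(h)z\big),\qquad t=(a/N^\circ,t').
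\]
Let $\mu_{y,N'}$ and $\mu^+_{y,N'}$ be the measures of the data $(G',g',\phi_y,E_y,P_y)$ and $(G',g',\psi,E_y,P_y)$. These data have complexity $H^{O(1)}$. In particular, $E_y$ has period $H^{O(1)}$ because $\gamma_y$ is a polynomial of that height. \emph{All of them have the same $G'$ and $g'$.}

By Proposition \ref{prop:fact}(c), replacing $\eps(n)$ with $\eps_\JJ(n/N)$ moves $\eps(n)\iota_a(h)z$ by at most $H^{O(1)-A}$. We apply that proposition with a larger $A$ and then replace $H$ by a fixed power. We may thus assume that $\#Y$, the heights of the points of $Y$, and all these complexities are at most $H$. Moreover, for $N\in\JJ$, the scale $N'$ is $H^A$-generic for $g'$, and
\begin{gather}
|\eps(n)\iota_a(h)z-\eps_\JJ(n/N)\iota_a(h)z|\le H^{-A}\qquad(n\in Q_N,\ y\in Y,\ |h|\le1),\label{eq:move}\\
\Big|\mu_N-\sum_{y\in Y}\mu_{y,N'}\Big|\le H^{-A}\sum_{y\in Y}\mu_{y,N'}^+.\label{eq:freeze}
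\end{gather}
By \eqref{eq:psi}, $\|\mu^+_{y,N'}\|_1\le1$. Put $c_y:=\sup_{N\in\JJ}\|\mu_{y,N'}\|_1$. We always take $A$ large, so Lemma \ref{lem:E}(b) and \eqref{eq:freeze} give
\begin{equation}\label{eq:mass}
c_y\le\|\mu_{y,N'}\|_1+H^{-2},\qquad\sum_{y\in Y}c_y\le\|\mu_N\|_1+2H^{-1}\qquad(N\in\JJ).
\end{equation}

\section{Exponential sum estimates}\label{sec:5}

Fix a datum of complexity at most $K$. Let $W$ be the space of real polynomials on $\RR^k\times G$ of weighted degree at most $D_1$, where each $n_i$ has weight $1$. The constant $D_1$ is taken large enough that $W$ contains $\xi\cdot P$ and the polynomial $\lambda$ constructed in Proposition \ref{prop:weyl}. For $\theta\in W$ write
\[
\theta(n,g(n)^{-1}h)=\sum_\alpha n^\alpha(\cL_\alpha\theta)(h),\qquad\theta_N(t,h):=\theta(Nt,g(Nt)^{-1}h).
\]
The maps $\cL_\alpha$ are linear, and $\theta(n,\gamma)=\theta_N(n/N,g(n)\gamma)$. Also
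\begin{equation}\label{eq:norm}
|\theta_N|=\max_\alpha N^\alpha|\cL_\alpha\theta|,\qquad|\theta|\le K^{O(1)}\max_\alpha|\cL_\alpha\theta|.
\end{equation}

\subsection{Weyl's inequality}
\begin{proposition}\label{prop:weyl}
There is a constant $C_0$ with the following property. If $N$ is $K^{C_0}$-generic and $|\widehat\mu_N(\xi)|\ge1/K$, then there is $\lambda\in W$ of height at most $K^{C_0}$ with $|(\xi\cdot P-\lambda)_N|\le K^{C_0}$.
\end{proposition}

\begin{proof}
Expand $\ind_E$ in additive characters. We find $w$, differing from $\xi\cdot P$ by a linear form of height at most $K$, such that
\begin{equation}\label{eq:large}
|\EE_{n\in Q_N}F(n/N,\tilde g(n))|\ge K^{-O(1)}.
\end{equation}
Here
\[
\tilde g(n):=(g(n),w(n,\cdot))\in G\ltimes V,\qquad F(t,(x,v)):=\sum_\gamma\phi(t,x\gamma)\ex(v(\gamma)).
\]
The function $F$ is right invariant under the lattice of $G\ltimes V$.

Apply Proposition \ref{prop:fact} to $\tilde g$, with $L=K^{O(1)}$ and a large constant $A$. Choose $C_0$ much larger. On the cell containing $N$ there are no variables $a$, since every $N_i>H$. So $\tilde g=\eps\,\iota(g')\rho$. We write $\eps=(\eps_1,\eps_2)$ and $\rho=(\rho_1,\rho_2)$. The group $\Gamma:=\iota(G')$ is connected, and its Lie algebra has a basis of height $H^{O(1)}$.

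\step1 \emph{$\Gamma$ does not contain all the constants.} Choose a sufficiently divisible $q\le H^{O(1)}$. The polynomial $\rho(n)^{-1}\iota(u)\rho(n+r)$ vanishes when $u=0$ and $r=0$. Hence it is integral for $n\in\ZZ^k$, $u\in q\ZZ^{m'}$ and $r\in q\ZZ^k$. Therefore Lemma \ref{lem:E}(a), for $G'$ and $g'$, applies to $F(t,\eps(Nt)\iota(x)\rho(n))$.

Suppose that $\iota(x_0)$ is the constant $1/2$. Then replacing $x$ by $x_0x$ changes the sign of this function, so its mean is zero. This contradicts \eqref{eq:large}.

\step2 \emph{$\Gamma$ projects onto $G$.} A proper connected subgroup of a nilpotent group does not map onto the abelianization. So otherwise a horizontal character $\chi$ with $0<|\chi|\le H^{O(1)}$ annihilates the projection. Then $\chi\circ g=\chi\circ\eps_1+\chi\circ\rho_1$. Clearing denominators gives \eqref{eq:res} with $L=H^{O(1)}$, although $N$ is $K^{C_0}$-generic.

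\step3 \emph{$\Gamma\cap V=\{0\}$.} This intersection is a linear subspace. Conjugation by $(x,v)$ acts on $V$ as a left translation, so by Step 2 the subspace is invariant under all left translations. A nonzero element of least weighted degree would be fixed by them, and hence be constant. Step 1 excludes this.

\step4 We now have $\Gamma=\{(x,v_x):x\in G\}$. Put $b(x):=v_x(0)$. Inverting the projection on Lie algebras shows that $b$ is a polynomial of bounded degree and height $H^{O(1)}$. The group law gives $v_x(x')=b(xx')-b(x')$. Comparing second components in $\tilde g=\eps\,\iota(g')\rho$, we get
\[
w(n,x)=\big[\rho_2(n)(x)-b(\rho_1(n)x)\big]+(b+\eps_2(n))\big(\eps_1(n)^{-1}g(n)x\big).
\]
The bracket has bounded degree and height $H^{O(1)}$. If $\theta$ is the last term, then $\theta_N(t,h)=(b+\eps_2(Nt))(\eps_1(Nt)^{-1}h)$. So $|\theta_N|\le H^{O(1)}$, and we take $\lambda:=\xi\cdot P-\theta$.
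\end{proof}

\subsection{Major arcs}
For rational $\lambda\in W$, let $\mathfrak G(\lambda)$ be the mean of the periodic function $\ind_E\,\ex(\lambda)$. Let $B\ge K$, and suppose that $\xi\cdot P=\lambda+\theta$, where $\lambda$ has height at most $B$ and $|\theta_N|\le B$. If $N$ is $B^C$-generic for a large constant $C$, then Lemma \ref{lem:E}(b) gives
\begin{equation}\label{eq:major}
\widehat\mu_N(\xi)=\mathfrak G(\lambda)\iint\phi(t,h)\ex(\theta_N(t,h))\,dt\,dh+O(1/B).
\end{equation}

We call scales $N,M$ \emph{$B$-matched at} $w\in W$ if
\[
N^\alpha|\cL_\alpha(w-\lambda)|\approx_BM^\alpha|\cL_\alpha(w-\lambda)|
\]
for every $\alpha$ and every $\lambda\in W$ of height at most $B$.

\begin{lemma}\label{lem:match}
There is a constant $C_1$ such that the following holds for every finite set $\II$ of $K^{C_1}$-generic scales.
\begin{itemize}
\item[(a)] If $N,M\in\II$ are $K^{C_1}$-matched at $\xi\cdot P$, then $|\widehat\mu_N(\xi)-\widehat\mu_M(\xi)|\lesssim1/K$.
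\item[(b)] There is a family $\ft$ on $\II$, tame at level $K^{O(1)}$, with $\|\widehat\mu-\ft\|_\infty\lesssim1/K$ and $\|\ft\|_\infty\le\sup_{N\in\II}\|\mu_N\|_1$.
\item[(c)] If $z\in W$ has integer coefficients and $|z_N|\le K$ for some $N\in\II$, then $z$ is constant.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By symmetry we may assume $|\widehat\mu_N(\xi)|\ge1/K$. Take $\lambda$ from Proposition \ref{prop:weyl} and put $\theta:=\xi\cdot P-\lambda$. Matching gives $|\theta_N-\theta_M|\le2K^{-C_1}$. Now use \eqref{eq:major} at both scales.

(b) By Lemma \ref{lem:cluster}(b) and \eqref{eq:approx}, there is a chart of level $K^{O(1)}$ for which $N\sim_\xi M$ implies the hypothesis of (a). Put $\ft_N(\xi):=\widehat\mu_M(\xi)$, where $M$ is the lexicographically first scale in $\II$ with $M\sim_\xi N$.

(c) The polynomial $z_N$ takes integer values at the points $(n/N,g(n)\gamma)$. By Lemma \ref{lem:E}(b), these points are $\delta$-dense in $[0,1]^{k+m}$, where $\delta$ is any prescribed negative power of $K$. So on this cube $z_N$ stays within $O(K\delta)$ of a single integer $c$. By \eqref{eq:norm}, $|z-c|\le K^{O(1)}\delta<1$. Hence $z=c$.
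\end{proof}

\subsection{A common chart for the frozen sums}
Lemma \ref{lem:match}(b) gives a separate chart for each $\widehat\mu_y$, and there are too many of these to combine. We show that, at every frequency, one chart serves most of the mass.

\begin{proposition}\label{prop:rigid}
There is a constant $C_2$, independent of $A$, with the following property. Apply Section \ref{sec:freeze} to a datum of complexity at most $K$, with $L\ge K^{C_2}$. Let the cell $\JJ$ contain a $K^{C_2}$-generic scale, and let $B\ge H$. Then there are a chart of level $B^{O(1)}$ and measurable sets $\Omega_y\subseteq[0,1)^d$, $y\in Y$, such that:
\begin{itemize}
\item[(a)] if $\xi\notin\Omega_y$ and $N\sim_\xi M$, then $N',M'$ are $B$-matched at $\xi\cdot P_y$;
\item[(b)] $\sum_{y\in Y}c_y\ind_{\Omega_y}(\xi)\lesssim K^{-2m-2}$ for every $\xi$.
\end{itemize}
\end{proposition}

\begin{proof}
In this proof $W$ and $\cL_\alpha$ refer to $(G',g')$. The map $y\mapsto P_y$ is a polynomial of some degree $D'=O(1)$. Let $Z:=\{0,\dots,D'\}^{k-k'+m}$. For a large constant $C$, put
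\[
d_\alpha(w,B):=\min_{\operatorname{height}(\lambda)\le B}|\cL_\alpha(w-\lambda)|,\qquad d^*_\alpha(\xi):=\max_{y\in Z}d_\alpha(\xi\cdot P_y,B^C).
\]
Let $\Omega_y$ be the set of $\xi$ such that, for some $\alpha$,
\begin{equation}\label{eq:bad}
d_\alpha(\xi\cdot P_y,B)<B^{-C}d_\alpha^*(\xi).
\end{equation}

\step1 We prove (a). At each $\xi$, the number $d_\alpha^*(\xi)$ equals one of $O(1)$ gauges of level $B^{O(1)}$. Let $y\in Y$. Lagrange interpolation from $Z$ gives $\lambda_1$ of height $B^{O(1)}$ with
\[
|\cL_\alpha(\xi\cdot P_y-\lambda_1)|\le B^{O(1)}d^*_\alpha(\xi).
\]
Suppose that $\xi\notin\Omega_y$ and that $\lambda$ has height at most $B$. Then $|\cL_\alpha(\xi\cdot P_y-\lambda)|\ge B^{-C}d_\alpha^*(\xi)$. So this number is within a factor $B^{O(1)}$ of $d_\alpha^*(\xi)$, or within a factor $2$ of $|\cL_\alpha(\lambda-\lambda_1)|$. Apply Lemma \ref{lem:cluster}(a) to the latter. We obtain $O(1)$ gauges, independent of $y$, and \eqref{eq:approx} gives (a).

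\step2 Fix $\xi$ and $\alpha$, and let $S$ be the set of $y\in Y$ satisfying \eqref{eq:bad}. We claim that a nonzero polynomial $F$ of degree at most $D'$ vanishes on
\[
\widetilde S:=\{(a,\iota_a(u)z):(a,z)\in S,\ u\in G'\}.
\]
Suppose not. Then no such polynomial vanishes on the subset where $u$ lies in a fixed, sufficiently large integer grid. The evaluations at these points span the dual of the space of polynomials of degree at most $D'$. Note that
\[
P_{(a,\iota_a(u)z)}(n',x)=P_{(a,z)}(n',xu).
\]
By Cramer's rule, each $P_y$ with $y\in Z$ is therefore a combination of $O(1)$ polynomials $P_{y_i}(n',xu_i)$ with $y_i\in S$. The coefficients have height $H^{O(1)}$.

Right translation by $u_i$ preserves $W$ and takes height $B$ to height $B^{O(1)}$. It increases $|\cL_\alpha\theta|$ by a factor of at most $H^{O(1)}$. So, for $C$ large and all $y\in Z$,
\[
d_\alpha(\xi\cdot P_y,B^C)\le B^C\max_{y'\in S}d_\alpha(\xi\cdot P_{y'},B)<d_\alpha^*(\xi).
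\]
This contradicts the definition of $d_\alpha^*$.

\step3 Let $F_1(t,x)$ be the multiple of $F(N^\circ t^\circ,\eps_\JJ(t)^{-1}x)$ with $|F_1|=1$, where $t=(t^\circ,t')$. Its degree is bounded independently of $A$. Let $\delta=K^{-C'}$. Choose a $K^{O(1)}\delta^{-1}$-Lipschitz function $0\le\Phi\le1$ that equals $1$ where $|x|\le K+1$ and $|F_1(t,x)|\le\delta$, and is supported where $|x|\le K+2$ and $|F_1(t,x)|\le2\delta$. The sublevel set estimate for polynomials \cite{CCW} gives $\int\Phi\le K^{O(1)}\delta^c$ for some $c>0$. Fix $C'$ so that this is at most $K^{-2m-2}$. Then choose $C_2$ large.

Let $N\in\JJ$ be $K^{C_2}$-generic. For $y\in S$, the polynomial $F_1(n/N,\cdot)$ vanishes at $\eps_\JJ(n/N)\iota_a(h)z$. Hence \eqref{eq:move} gives
\[
\phi(n/N,\eps_\JJ(n/N)\iota_a(h)z)\le\Phi(n/N,\eps(n)\iota_a(h)z).
\]
By \eqref{eq:split} and Lemma \ref{lem:E}(b),
\[
\sum_{y\in S}\|\mu_{y,N'}\|_1\le\EE_{n\in Q_N}\sum_\gamma\Phi(n/N,g(n)\gamma)\lesssim K^{-2m-2}.
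\]
Use \eqref{eq:mass} and sum over $\alpha$ to get (b).
\end{proof}

\section{Multi-parameter multi-frequency theory}\label{sec:6}

\subsection{Proof of Theorem \ref{thm:log}}
We replace jump counting by majorization with positive matrices. Majorization can be applied in one parameter after another. For a function $F$ on $\RR^R$ with values in positive semidefinite matrices, put $\|F\|_q:=(\int\operatorname{tr}F^q)^{1/q}$. We use the following case of the noncommutative maximal ergodic theorem.

\begin{theorem}[Junge--Xu {\cite[Section 4]{JX}}; see also Mei \cite{Mei}]\label{thm:JX}
Let $1<q\le2$ and $i\in[R]$. For every such $F$ there is a matrix function $F^\dagger$ with $\|F^\dagger\|_q\le C(q-1)^{-2}\|F\|_q$ such that, for every $r>0$,
\[
\frac1{2r}\int_{-r}^rF(x+se_i)\,ds\le F^\dagger(x)\quad\text{for almost every }x.
\]
The constant $C$ is absolute. In particular, it does not depend on the size of the matrices.
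\end{theorem}

For $U\in(0,\infty)^R$, let $\varphi_U$ have Fourier transform $\prod_i\eta(U_i\theta_i)$. We give $\CC^\Lambda$ the Euclidean norm.

\begin{lemma}\label{lem:smooth}
Let $\Lambda\subset\RR^R$ be $1$-separated, with $\#\Lambda\le K$. If $f=(f_\lambda)\in L^2(\RR^R;\CC^\Lambda)$ has Fourier support in $[-2,2]^R$, then
\begin{equation}\label{eq:smooth}
\Big\|\sup_U\Big|\sum_{\lambda\in\Lambda}\ex(-\lambda\cdot x)\,\varphi_U*f_\lambda(x)\Big|\Big\|_{L^2_x}\lesssim(\log K)^R\|f\|_2.
\end{equation}
\end{lemma}

\begin{proof}
We may restrict $U$ to a finite set. For vectors $c_U\in\CC^\Lambda$, define a norm by
\[
\mathcal N((c_U)_U)^2:=\sup_{x_0\in\RR^R}\int_{x_0+[0,1]^R}\sup_U\Big|\sum_\lambda\ex(-\lambda\cdot y)c_{U,\lambda}\Big|^2dy.
\]
Separation gives $\int_{x_0+[0,1]^R}|\sum_\lambda c_\lambda\ex(-\lambda\cdot y)|^2dy\lesssim\sum_\lambda|c_\lambda|^2$. Diagonalizing a matrix $F$, we deduce that
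\begin{equation}\label{eq:trace}
c_Uc_U^*\le F\text{ for all }U\quad\Longrightarrow\quad\mathcal N((c_U)_U)^2\lesssim\operatorname{tr}F.
\end{equation}

For an arbitrary function $f:\RR^R\to\CC^\Lambda$, put $\mathcal Sf(x):=\mathcal N((\varphi_U*f(x))_U)$. By the Cauchy--Schwarz inequality,
\[
(\varphi_U*f)(\varphi_U*f)^*\lesssim|\varphi_U|*(ff^*).
\]
Each one-dimensional factor of $|\varphi_U|$ is bounded by a superposition of centered averages of total mass $O(1)$. Apply Theorem \ref{thm:JX} once in each variable, with $q=1+1/\log K$. We obtain one matrix function $F$ that majorizes the right side for all $U$, with
\[
\|F\|_q\lesssim(\log K)^{2R}\|ff^*\|_q=(\log K)^{2R}\|f\|_{2q}^2.
\]
H\"older's inequality gives $\operatorname{tr}F\le K^{1-1/q}(\operatorname{tr}F^q)^{1/q}$, and $K^{1-1/q}\lesssim1$. So \eqref{eq:trace} yields
\[
\|\mathcal Sf\|_{2q}\lesssim(\log K)^R\|f\|_{2q}.
\]
The strong maximal theorem gives $\|\mathcal Sf\|_{3/2}\lesssim K^{1/2}\|f\|_{3/2}$. Interpolate these bounds for the underlying linear operator. At the exponent $2$, the second bound has weight $O(1/\log K)$. Hence $\|\mathcal Sf\|_2\lesssim(\log K)^R\|f\|_2$.

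In \eqref{eq:smooth}, replace $x$ by $x+y$ and average over $y\in[0,1]^R$. Expand $\varphi_U*f(x+y)$ in its Taylor series at $x$. The left side is then at most $\sum_\beta\|\mathcal S\partial^\beta f\|_2/\beta!$. Since $\|\partial^\beta f\|_2\le(4\pi)^{|\beta|}\|f\|_2$, the lemma follows.
\end{proof}

Call a one-parameter family of multipliers $(a_U)$ \emph{negligible} if $\sum_U|a_U|^2\lesssim1$. For any other family $(b_{U'})$,
\[
\big\|\sup_{U,U'}|\mathcal T[a_Ub_{U'}]f|\big\|_2^2\le\sum_U\big\|\sup_{U'}|\mathcal T[b_{U'}]\mathcal T[a_U]f|\big\|_2^2.
\]
So negligible factors, with their own parameters, cost only a constant in an $L^2$ maximal estimate.

To prove Theorem \ref{thm:log}, we may assume that $f$ has Fourier support in $\Lambda+\Delta_0$. At $\lambda+\theta$ the multiplier is $\prod_i\ind_{|\theta_i|<2^{-j_i-1}}$. Each factor is $\eta(2^{j_i}\theta_i)$ plus a negligible family. Multiply out and discard the negligible factors. Each remaining product is covered by Lemma \ref{lem:smooth}, with $U_i=1$ for the missing indices.\qed

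\subsection{Tame families}
\begin{proposition}\label{prop:tame}
If $\ft$ is tame at level $B$, then $\|\ft\|_*\lesssim(\log B)^{O(1)}\|\ft\|_\infty$.
\end{proposition}

\begin{proof}
\step1 For fixed $\xi$, the values of $N^{\alpha_i}\delta_i(\xi)$ lie in a geometric progression of ratio $\tau$. The class of $N$ is therefore determined by comparing these values with $O(\log B)$ fixed thresholds. So $\ft_N$ is a sum of $O((\log B)^{O(1)})$ terms
\[
c(\xi)\prod_{i\in S}\ind_{N^{\alpha_i}\delta_i(\xi)\le\tau^{l_i}},\qquad\|c\|_\infty\le\|\ft\|_\infty.
\]
Absorb the thresholds into the gauges, and treat the $U_i=N^{\alpha_i}$ as independent parameters in a finite range. It suffices to bound the maximal norm of
\[
\prod_{i=1}^R\Pi^i_{U_i},\qquad\Pi_U^i(\xi):=\ind_{U|\ell_i(\xi)-b_i(\xi)|\le1},
\]
by $O((\log B)^{2R})$. We may do this on $L^2(\RR^d)$. Indeed, functions $F_U$ with spectrum in $[0,1]^d$ satisfy $F_U=\varphi*F_U$ for one Schwartz function $\varphi$. Hence $\|\sup_U|F_U|\|_{\ell^2(\ZZ^d)}\lesssim\|\sup_U|F_U|\|_{L^2(\RR^d)}$.

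\step2 For each $i$, split the range of $U$ into $O(B^2)$ intervals $I$, with endpoints $U_I^-\le U_I^+$. We arrange that either $I$ is a point, or any two values $b,b'$ of $b_i$ satisfy
\begin{equation}\label{eq:dich}
U_I^-|b-b'|\ge10\quad\text{or}\quad U_I^+|b-b'|\le1/10.
\end{equation}
For $U\in I$ we have $\Pi^i_U=\Pi^i_{U_I^+}+\ind_{\Omega_I}\Pi^i_U$, where $\ind_{\Omega_I}:=\Pi^i_{U_I^-}-\Pi^i_{U_I^+}$. The sets $\Omega_I$ are disjoint. Apply the binary decomposition of Rademacher and Menshov to the decreasing sequence $\Pi^i_{U_I^+}$. It gives $O(\log B)$ families of disjoint sets, such that each $\Pi^i_{U_I^+}$ is a sum of indicators, with at most one set from each family.

Multiply out. In each of the $O((\log B)^R)$ terms, bound the supremum over the choice of sets by a square sum, and use Plancherel's theorem. It remains to bound a product over some of the indices, with each $U_i$ in one interval $I_i$ satisfying \eqref{eq:dich}. The frequency is restricted to $\Omega_{I_i}$ for each of these indices.

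\step3 The second alternative in \eqref{eq:dich} is an equivalence relation. Let $\Lambda_i$ be a set of representatives. On $\Omega_{I_i}$, the function $\Pi_U^i$ equals $\sum_{\lambda\in\Lambda_i}\eta(U(\ell_i(\xi)-\lambda))$ unless $1/2\le U|\ell_i(\xi)-b_i(\xi)|\le3$. So the difference is negligible.

We are left with products of the smooth sums. If the $\ell_i$ are the coordinate functions, rescale them by $U_{I_i}^-$ and apply Lemma \ref{lem:smooth} to $\prod_i\Lambda_i$. The general case follows by transference \cite{Cal} to the flow $x\mapsto x+\sum_it_i\ell_i$ on $\RR^d$.
\end{proof}

\subsection{Rational frequencies and arbitrary directions}
Let $\Sigma_B:=\bigcup_{q\le B}q^{-1}\ZZ^s$. Write $\|a\|_{M_r}$ for the multiplier norm on $L^r(\RR^s)$. We need the Ionescu--Wainger theorem \cite{IW} in the form for canonical fractions due to Kosz, Mirek, Peluse, Wan and Wright.

\begin{theorem}[\cite{KMP}]\label{thm:IW}
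Let $1<p<\infty$, and let $r>\max\{p,p'\}$ be an even integer. There is a constant $C_3\ge3$ such that the following holds for every $\kappa>0$. If $a$ is supported in $|\theta|\le B^{-C_3}$, then the periodic multiplier $\sum_{\lambda\in\Sigma_B}a(\cdot-\lambda)$ has norm $O_\kappa(B^\kappa\|a\|_{M_r})$ on $\ell^p(\ZZ^s)$.
\end{theorem}

Take $B$ to be an integer, and put
\[
\varphi(\theta):=\prod_{j=1}^s\eta(4B^{C_3}\theta_j),\qquad\omega_\zeta(u):=\eta(Bu)+\big(\eta(u/B)-\eta(Bu)\big)\ex(\zeta u).
\]

\begin{proposition}\label{prop:IW}
Let $1<p\le2$ and $\kappa>0$. Let $\ell_1,\dots,\ell_R$ be any real linear forms, let $|\zeta_i|\le B$, and let $x_0\in\ZZ^s$. Then the maximal operator of the multipliers
\[
w\mapsto\sum_{\lambda\in\Sigma_B}\ex(x_0\cdot\lambda)\varphi(w-\lambda)\prod_{i=1}^R\omega_{\zeta_i}(U_i\ell_i(w-\lambda)),\qquad U\in\DD^R,
\]
has norm $O_\kappa(B^\kappa)$ on $\ell^p(\ZZ^s)$, uniformly in the $\ell_i$, the $\zeta_i$ and $x_0$.
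\end{proposition}

As in \cite[Section 6]{BMSW}, we use the Rademacher--Menshov inequality for a few scales and periodicity for the others. An extra argument is needed because the directions may be irrational.

\begin{proof}
\step1 Let $\mathcal X$ be the space of $f\in\ell^1(\ZZ^s)$ with spectrum within $B^{-C_3}/2$ of $\Sigma_B$. For smooth $a$, let $a^\sharp$ be the operator on $\mathcal X$ that multiplies $\widehat f(\lambda+\theta)$ by $a(\theta)$. Then $(ab)^\sharp=a^\sharp b^\sharp$. By Theorem \ref{thm:IW} and a cutoff, $a^\sharp$ has $\ell^p$ norm $O_\kappa(B^\kappa\|a\|_{M_r})$.

We have $\ex(x_0\cdot\lambda)=\ex(x_0\cdot w)\ex(-x_0\cdot(w-\lambda))$. So the first two factors in the multiplier define an operator into $\mathcal X$ of norm $O_\kappa(B^\kappa)$. It remains to bound the product of the other factors on $\mathcal X$. We restrict $U$ to a finite range.

Call $\mathcal Sf=(\sum_j|a_j^\sharp f|^2)^{1/2}$ \emph{admissible} if $\|\sum_j\pm a_j\|_{M_r}\lesssim(\log B)^2$ for all signs. By the Khintchine and Marcinkiewicz--Zygmund inequalities, such an operator has norm $O_\kappa(B^\kappa)$ on $\ell^p$. The same holds for its $\ell^2$-valued extension.

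Fix $v\in\RR^s$ with $|v|=1$, and put
\[
\mathcal Z:=B!\,\ZZ^s,\qquad\cC_U:=[-U,U]v+[-1,1]^s,\qquad\mathcal Mf:=|f|+\sup_U\EE_{y\in\mathcal Z\cap3\cC_U}|f(\cdot-y)|.
\]
The bodies $\cC_U$ are nested, convex and symmetric. Tripling such a body multiplies its number of lattice points by $O(1)$. So Vitali's argument bounds $\mathcal M$ on $\ell^p$, uniformly in $v$ and $B$. Since $p\le2$, interpolation between $\ell^p(\ell^p)$ and $\ell^p(\ell^\infty)$ bounds it on $\ell^p(\ell^2)$.

We shall prove that, for $U$ in a geometric progression of ratio $\tau$ and $f\in\mathcal X$,
\begin{equation}\label{eq:ptwise}
\sup_U|\omega_\zeta(Uv\cdot\theta)^\sharp f|\lesssim\sum_\nu c_\nu\,\mathcal M(\mathcal S_\nu f),\qquad\sum_\nu c_\nu\lesssim\log B.
\end{equation}
Here the $c_\nu\ge0$ and the admissible $\mathcal S_\nu$ do not depend on $f$. The operator $\mathcal M$ is monotone, and all the $a^\sharp$ commute. So \eqref{eq:ptwise} removes one parameter from the $\ell^2$-valued form of the desired estimate. Induction on $R$ then proves the proposition.

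\step2 Let $\sigma$ be the Fourier transform of a smooth probability density supported in $[-1,1]$. Put $\sigma_U(\theta):=\sigma(Uv\cdot\theta)$. The family $\omega_\zeta(Uv\cdot\theta)-\sigma_U(\theta)$ gives an admissible square function. Indeed, $\omega_\zeta-\sigma$ is a sum of $O(\log B)$ one-dimensional Littlewood--Paley pieces, with kernels shifted by at most $O(B^2)$ times their width. For each piece, the signed sum over $U$ has bounded multiplier and H\"ormander constant $O(\log B)$. So we may replace $\omega_\zeta$ by $\sigma$.

We may also assume $U\ge1$. For $U<1$, the function $\sigma_U-1$, cut off smoothly near the unit cube, has $M_r$ norm $O(U)$.

Let $V(U)$ be the span of $\mathcal Z\cap s^{-1}\cC_U$. It increases with $U$. Put $S:=s(2sB!)^s$, and call $U$ \emph{regular} if $V(SU)=V(U)$. Only $O(\log S)\le B^{O(1)}$ scales are not regular. For these, the Rademacher--Menshov inequality bounds $\sup_U|\sigma_U^\sharp f|$ by $O(\log B)$ square functions. They are admissible by Mikhlin's theorem.

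\step3 The regular scales fall into at most $s+1$ classes according to $V(U)$. Fix a class, let $U_0$ be its least element, and let $U$ belong to it. By Dirichlet's theorem there are $1\le j\le S/s$ and $y_1\in\mathcal Z$ with $|y_1-jUv|\le1/(2s)$. Then $y_1\in V(SU)=V(U_0)$.

For $|t|\le U$, the point $ty_1/(jU)$ lies in $V(U_0)$ and is within $1/2$ of $tv$. Expand it in a basis taken from $\mathcal Z\cap s^{-1}\cC_{U_0}$, and round the coefficients. We obtain
\begin{equation}\label{eq:synd}
y(t)\in\mathcal Z\quad\text{with}\quad y(t)-tv\in\cC_{U_0}.
\end{equation}

\step4 Put $f_0:=\eta(U_0v\cdot\theta)^\sharp f$. The multiplier $\sigma_U(\theta)(1-\eta(U_0v\cdot\theta))$ has $M_r$ norm $O(U_0/U)$, so we may replace $f$ by $f_0$. Put
\[
\Theta_y:=\ex(y\cdot\theta)^\sharp,\qquad f^*:=\sup_{y\in2\cC_{U_0}}|\Theta_yf_0|.
\]
On the spectrum of $f_0$, both $\theta$ and $U_0v\cdot\theta$ are bounded. Expand $\ex(y\cdot\theta)$ in powers of these $s+1$ variables. This gives $f^*\le\sum_\beta C^{|\beta|}|a_\beta^\sharp f|/\beta!$, with $\|a_\beta\|_{M_r}\lesssim1$.

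For $y\in\mathcal Z$, the operator $\Theta_y$ is translation by $y$. So \eqref{eq:synd} gives
\[
|\Theta_{tv}f_0(x)|\le\EE_{y\in y(t)+(\mathcal Z\cap\cC_{U_0})}f^*(x-y),\qquad|t|\le U.
\]
Each $y$ occurring here lies in $3\cC_U$, and it occurs only for $t$ in an interval of length $O(U_0)$. Moreover, $O(U/U_0)$ translates of $\frac12\cC_{U_0}$ cover $3\cC_U$. Hence
\[
\#(\mathcal Z\cap3\cC_U)\lesssim(U/U_0)\,\#(\mathcal Z\cap\cC_{U_0}).
\]
Averaging over $|t|\le U$ now gives $|\sigma_U^\sharp f_0|\lesssim\mathcal Mf^*$. This proves \eqref{eq:ptwise}.
\end{proof}

\section{Multi-parameter circle method: Proof of Theorem \ref{thm:model}}\label{sec:7}

Both inductions below are on the type $(k,m)$, and treat all degrees at once. The case $k=0$ is trivial, since there is only one scale.

\subsection{Approximation in $\ell^2$}
\begin{proposition}\label{prop:l2}
There is a constant $C_4$ with the following property. For a datum of complexity at most $K$ and a finite set $\II$ of $K^{C_4}$-generic scales, the family $\ft$ of Lemma \ref{lem:match}(b) satisfies
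\[
\|\widehat\mu-\ft\|_*\lesssim K^{-1/2}.
\]
\end{proposition}

\begin{proof}
Let $k\ge1$ and $C_4:=\max\{1,C_1,C_2\}$.

\step1 Put $K_l:=K^{2^l}$, and let $\II_l$ be the set of $K_l^{C_4}$-generic scales in $\II$. These sets decrease and are eventually empty. Let $\ft^l$ be given on $\II_l$ by Lemma \ref{lem:match}(b), with parameter $K_l$. Then
\[
\widehat\mu-\ft^0=\sum_{l\ge0}\ind_{\II_{l+1}}(\ft^{l+1}-\ft^l)+\sum_{l\ge0}\ind_{\II_l\setminus\II_{l+1}}(\widehat\mu-\ft^l).
\]
By Proposition \ref{prop:tame}, the $l$-th term of the first sum has maximal norm $O(K_l^{-1/2})$. We prove the same for the second sum. Renaming $K_l$ as $K$, we may take $l=0$.

\step2 Apply Section \ref{sec:freeze} with $L=K^{2C_4}$. There are $O((\log K)^{O(1)})$ cells, and $K\le H\le K^{O(1)}$. So it suffices to prove that
\begin{equation}\label{eq:goal}
\|\widehat\mu-\ft^0\|_*\lesssim K^{-1}(\log K)^{O(1)}\quad\text{on }\JJ\cap(\II_0\setminus\II_1)
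\end{equation}
for each cell $\JJ$ meeting $\II_0\setminus\II_1$. All families are now restricted to this set.

By Proposition \ref{prop:fact}(d), the frozen data have smaller type. Their dimensions and degrees are bounded independently of $A$. So we can fix $A$ large enough for the induction hypothesis and Lemma \ref{lem:match} to apply to them, with parameter $H^4$. We obtain families $\ft_y$, tame at level $K^{O(1)}$, with
\[
\|\ft_y\|_\infty\le c_y,\qquad\|\widehat\mu_y-\ft_y\|_*\lesssim H^{-2}.
\]
In the same way, induction and Proposition \ref{prop:tame} give $\|\widehat\mu_y^{\,+}\|_*\lesssim(\log K)^{O(1)}$. Hence, by \eqref{eq:freeze},
\begin{equation}\label{eq:s2}
\Big\|\widehat\mu-\sum_y\ft_y\Big\|_*\lesssim K^{-1}(\log K)^{O(1)}.
\end{equation}

\step3 Apply Proposition \ref{prop:rigid}, where $B=H^{O(1)}$ is the matching level required by Lemma \ref{lem:match}(a) for the frozen data. Put $\ft^*_{y,N}(\xi):=\widehat\mu_{y,M'}(\xi)$, where $M$ is the first scale equivalent to $N$ in the common chart. Outside $\Omega_y$ we have $|\widehat\mu_y-\ft_y^*|\lesssim H^{-4}$. Write
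\begin{equation}\label{eq:three}
\sum_y\ft_y=\ft^*+\sum_y\ind_{\Omega_y^c}(\ft_y-\ft^*_y)+\sum_y\ind_{\Omega_y}\ft_y,\qquad\ft^*:=\sum_y\ind_{\Omega_y^c}\ft_y^*.
\end{equation}
The family $\ft^*$ is tame at level $K^{O(1)}$, because all its terms use the same chart.

Each term in the middle sum is tame and has supremum norm $O(H^{-2})$. So this sum has maximal norm $O(H^{-1}(\log K)^{O(1)})$. For the last sum, Proposition \ref{prop:tame} and the Cauchy--Schwarz inequality give
\begin{align*}
\sum_y\big\|\sup_N|\mathcal T[\ind_{\Omega_y}\ft_{y,N}]f|\big\|_2
&\lesssim(\log K)^{O(1)}\sum_yc_y\|\ind_{\Omega_y}\widehat f\|_2\\
&\le(\log K)^{O(1)}\Big(\sum_yc_y\Big)^{1/2}\Big\|\sum_yc_y\ind_{\Omega_y}\Big\|_\infty^{1/2}\|f\|_2.
\end{align*}
By \eqref{eq:mass}, $\sum_yc_y\lesssim K^{2m}$. By Proposition \ref{prop:rigid}(b), the right side is therefore $O(K^{-1}(\log K)^{O(1)}\|f\|_2)$.

\step4 From \eqref{eq:s2} and \eqref{eq:three} we get $\|\widehat\mu-\ft^*\|_*\lesssim K^{-1}(\log K)^{O(1)}$. The maximal norm dominates the supremum norm, and $\|\widehat\mu-\ft^0\|_\infty\lesssim K^{-1}$. Hence the tame family $\ft^*-\ft^0$ has supremum norm $O(K^{-1}(\log K)^{O(1)})$. One more application of Proposition \ref{prop:tame} proves \eqref{eq:goal}.
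\end{proof}

\subsection{Proof of Theorem \ref{thm:model}(b)}
Let $L\ge K$. Since $g$ is irrational, all scales in \eqref{eq:osc} are $L^{C_4}$-generic once $M_1$ is large. Apply Proposition \ref{prop:l2} with parameter $L$. The error $\widehat\mu-\ft$ contributes $O(JL^{-1}\|f\|_2^2)$.

Let $\Xi_j$ be the set of $\xi$ for which $\ft_N(\xi)$ is not constant on the $j$-th cube of scales. If $\xi\in\Xi_j$, then for some pair $(\alpha,\delta)$ of the chart with $l:=\alpha_1+\dots+\alpha_k\ge1$, the interval $[M_j^l\delta(\xi),M_{j+1}^l\delta(\xi)]$ meets $[L^{-O(1)},L^{O(1)}]$. So each $\xi$ belongs to $O(\log L)$ sets $\Xi_j$. By Proposition \ref{prop:tame}, the contribution of $\ft$ is
\[
\lesssim K^{4m}(\log L)^{O(1)}\sum_j\|\ind_{\Xi_j}\widehat f\|_2^2\lesssim K^{4m}(\log L)^{O(1)}\|f\|_2^2.
\]
Choose $L$ large in terms of $\kappa$.\qed

\subsection{Proof of Theorem \ref{thm:model}(a)}\label{sec:lp}
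We may assume that $P$ has integer coefficients and $P(0)=0$. Indeed, dilating or translating all the measures by the same integers does not change the norm. It replaces $K$ by a power.

Put $c:=\sup_{N\in\II}\|\mu_N\|_1+K^{-1}$, and fix $1<p_0<\min\{p,2\}$. We shall show that, for each $L\ge K$, one can write $\widehat\mu=\mathfrak a+\mathfrak e$ on $\II$ with
\begin{equation}\label{eq:two}
\big\|\sup_N|\mathcal T[\mathfrak a_N]f|\big\|_{p_0}\lesssim_\kappa L^\kappa c\,\|f\|_{p_0}\quad\text{for all }\kappa>0,\qquad\|\mathfrak e\|_*\lesssim L^{-1/2}.
\end{equation}
Let $C$ be a large constant, to be fixed by Steps 2 and 3.

\step1 On the scales that are not $L^C$-generic, take $\mathfrak a=\widehat\mu$. Apply Section \ref{sec:freeze} with parameter $L^C$. On each cell, use the induction hypothesis with parameter $H^2$. By \eqref{eq:freeze} and \eqref{eq:mass}, the maximal norm on the cell is
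\[
\lesssim_\kappa H^\kappa\sum_{y\in Y}(c_y+H^{-2}+H^{-A})\lesssim H^\kappa c.
\]
This suffices, since $H\le L^{O(1)}$, there are $O((\log L)^{O(1)})$ cells, and $\kappa$ is arbitrary.

\step2 From now on the scales are $L^C$-generic. Identify $W_0:=\{w\in W:w(0)=0\}$ with $\RR^s$ through the coefficients. Write
\[
\theta_N(t,h)=\sum_{i=1}^RN^{\alpha_i}\ell_i(\theta)\zeta_i(t,h),
\]
where the $\zeta_i$ are distinct monomials and the $\ell_i$ are linear forms. Let the integer $B$ be comparable to a large fixed power of $L$. Define
\[
\mathfrak b_N(w):=\sum_{\lambda\in\Sigma_B}\mathfrak G(\lambda)\iint\phi(t,h)\prod_{i=1}^R\omega_{\zeta_i(t,h)}\big(N^{\alpha_i}\ell_i(w-\lambda)\big)\,dt\,dh,
\]
and put $\mathfrak a_N(\xi):=\mathfrak b_N(\xi\cdot P)$.

Let $w=\xi\cdot P$. Only $\lambda$ with $|(w-\lambda)_N|\le2B$ contribute. By \eqref{eq:norm}, they have height $B^{O(1)}$. By Lemma \ref{lem:match}(c), with parameter $4B^3$, there is at most one of them. If there is one, then \eqref{eq:major} and the estimate $\omega_\zeta(u)=\eta(u/B)\ex(\zeta u)+O(|\zeta|/B)$ give
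\[
\mathfrak a_N(\xi)=\widehat\mu_N(\xi)\prod_i\eta\big(N^{\alpha_i}\ell_i(w-\lambda)/B\big)+O(1/L).
\]
If $|\widehat\mu_N(\xi)|\ge1/L$, then Proposition \ref{prop:weyl}, after removing a constant term, provides $\lambda\in\Sigma_B$ with $|(w-\lambda)_N|\le B$. The product then equals $1$. So in all cases $|\widehat\mu_N-\mathfrak a_N|\lesssim1/L$.

The function $\omega_\zeta$ equals $1$ for $|u|\le1/B$ and vanishes for $|u|\ge2B$. Lemma \ref{lem:cluster}(b), applied to each $\ell_i$, shows that $\mathfrak a$ is tame at level $L^{O(1)}$. Compare $\mathfrak a$ with the tame family of Proposition \ref{prop:l2}, using Proposition \ref{prop:tame}. This gives $\|\widehat\mu-\mathfrak a\|_*\lesssim L^{-1/2}$.

\step3 Let $C'$ be large compared with the constant $C_3$ for $p_0$. Split the scales into cells $\JJ$ as in \eqref{eq:cells}, for the forms $\ell_i$ and the level $B^{2C'}$. On a cell put
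\[
\|\theta\|_\JJ:=\max_i\min_{N\in\JJ}N^{\alpha_i}|\ell_i(\theta)|.
\]
Suppose that $z\in\ZZ^s$ has $\|z\|_\JJ\le B^{C'}$. By \eqref{eq:norm}, its height is at most $B^{2C'}$. So \eqref{eq:cells} gives $|z_N|\le B^{C'}$ throughout $\JJ$, and Lemma \ref{lem:match}(c) forces $z=0$.

By Mahler's transference theorem \cite[Chapter VIII]{Cas}, the dual lattice has a basis whose elements have dual norm $O(B^{-C'})$. Use this basis as coordinates. The change lies in $GL_s(\ZZ)$, so it preserves $\Sigma_B$ and all $\ell^{p_0}$ norms. In the new coordinates, the set $\|\theta\|_\JJ\le2B$ lies where $\varphi=1$. We may therefore insert the factor $\varphi(w-\lambda)$ into $\mathfrak b_N$ for $N\in\JJ$.

Evaluation at $(n,\gamma)$ is an integer linear form on $W_0$. Averaging modulo $B!$, we get $\mathfrak G(\lambda)=\int\ex(x_0\cdot\lambda)\,d\nu(x_0)$ for $\lambda\in\Sigma_B$, where $\nu$ is a positive measure on $\ZZ^s$ of mass $\mathfrak G(0)$. Proposition \ref{prop:IW} and Minkowski's inequality bound the maximal norm of $(\mathfrak b_N)_{N\in\JJ}$ on $\ell^{p_0}(\ZZ^s)$ by
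\[
O_\kappa\Big(B^\kappa\,\mathfrak G(0)\int\phi\Big).
\]
By Lemma \ref{lem:E}(b), $\mathfrak G(0)\int\phi\lesssim c$. The multipliers $\mathfrak b_N$ are smooth and periodic, so their kernels are summable. Transference along the homomorphism $\xi\mapsto\xi\cdot P$ gives the same bound for $\mathfrak a$. Summing over the cells proves \eqref{eq:two}.

\step4 Let $F\subset\ZZ^d$ be finite and let $0<\delta<1$. Take $L=(K/\delta)^2$ in \eqref{eq:two}. Since $c\ge1/K$, Chebyshev's inequality gives
\[
\#\Big\{\sup_{N\in\II}\mu_N*\ind_F>\delta c\Big\}\lesssim_\kappa\big((L^\kappa/\delta)^{p_0}+1\big)\#F\lesssim K^{4\kappa}\delta^{-p_1}\#F,
\]
where $p_1:=p_0(1+2\kappa)$. For $\delta\ge1$ the set is empty. Thus the maximal operator has restricted weak type $(p_1,p_1)$, with constant $O_\kappa(K^{4\kappa}c)$. Its norm on $\ell^\infty$ is at most $c$. For small $\kappa$ we have $p_1<p$, and Marcinkiewicz interpolation completes the proof of Theorem \ref{thm:model}.\qed

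\end{document}
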